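\documentclass[12pt,a4paper]{amsart}
\usepackage{geometry}
\usepackage{amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\eps}{\epsilon}
\newcommand{\bd}{{\bar d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

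\begin{document}

\title[Regularity without Rigidity]{Anosov Systems with Analytic Distributions: Small Divisors, Renormalization, and Non-Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no amount of regularity of the Anosov splitting forces an Anosov diffeomorphism to be algebraic. For every sufficiently large $d$ we construct a real analytic, volume preserving Anosov diffeomorphism $f$ of $\TT^d$ such that:
\begin{itemize}
\item the stable and unstable distributions of $f$ are real analytic;
\item $f$ is not $C^1$ conjugate to an automorphism of an infra-nilmanifold;
\item the stable leaves of $f$ are the orbits of an analytic flow which is topologically conjugate, but not $C^1$ conjugate, to a Diophantine linear flow.
\end{itemize}
In particular, the invariant connection in the rigidity theorem of Benoist and Labourie cannot be dispensed with. The examples come from a non-trivial fixed point of a renormalization operator for flows on the torus. In high dimension this fixed point is exponentially close to the linear flow, and it can be constructed without computer assistance.
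\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Anosov systems and their invariant distributions}
A diffeomorphism $f$ of a closed manifold $M$ is \emph{Anosov} if there is a $Df$-invariant splitting
\[
TM=E^s\oplus E^u
\]
such that some iterate of $Df$ contracts $E^s$ and expands $E^u$. The basic examples are the hyperbolic automorphisms of tori and of infra-nilmanifolds. We say that $f$ is \emph{$C^r$-rigid} if it is $C^r$ conjugate to such an automorphism. Every Anosov diffeomorphism of a torus is $C^0$-rigid \cite{Fr,Man}, while $C^1$-rigidity is destroyed by changing the derivative at a fixed point.

The distributions $E^s$ and $E^u$ are H\"older continuous, and they are usually not $C^2$, even if $f$ is analytic \cite{Ano}. On the other hand they are smooth whenever $f$ is $C^\infty$-rigid. This paper is about the converse.

\subsection{Regularity of the splitting vs rigidity}
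There is much evidence that smooth invariant distributions are a sign of algebraic structure.
\begin{itemize}
\item On $\TT^2$, an Anosov diffeomorphism with smooth splitting is $C^\infty$-rigid. This goes back to Avez \cite{Av}, and the regularity needed was lowered by Hurder--Katok \cite{HK} and Ghys \cite{Gh}.
\item Flaminio and Katok \cite{FK} proved the same for symplectic Anosov diffeomorphisms of $\TT^4$.
\item In any dimension, Benoist and Labourie \cite{BL} proved that a $C^\infty$ Anosov diffeomorphism with $C^\infty$ splitting is $C^\infty$-rigid if it preserves a smooth affine connection. This covers all symplectic examples. Contact Anosov flows were treated in \cite{BFL}.
\item Xu and Zhang \cite{XZ} proved that a volume preserving partially hyperbolic Anosov diffeomorphism of $\TT^3$ with contracting center is $C^\infty$-rigid as soon as its strong stable and center distributions exceed their critical H\"older exponents.
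\end{itemize}
The non-rigid examples with regular splitting, such as those in \cite{dlL,XZ}, have finitely differentiable distributions. Moreover, a sufficiently high finite regularity of the splitting, depending on the system, implies $C^\infty$ regularity \cite{Has}. These results lead to the following problem, which to our knowledge has been open since the time of \cite{FK,BL}.

\begin{problem}\label{prob}
Is every $C^\infty$ Anosov diffeomorphism with $C^\infty$ stable and unstable distributions $C^\infty$-rigid? Is this true at least when a volume is preserved?
\end{problem}

\subsection{Analytic distributions without rigidity}
Our main result answers both questions in the negative.

\begin{theorem}\label{thm main}
There is $d_0$ such that for every $d\ge d_0$ there is a real analytic Anosov diffeomorphism $f$ of $\TT^d$ with the following properties.
\begin{enumerate}
\item $f$ preserves a real analytic volume form.
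\item $E^u$ is a constant distribution of codimension one, and $E^s$ is spanned by a real analytic vector field $X$ with $f_*X=\lambda X$ for a constant $\lambda\in(0,1)$.
\item $f$ is not $C^1$-rigid.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}[(1)]
\item The obstruction in (3) is the periodic data: $f$ is homotopic to an automorphism $L$, it fixes $0$, and $\tr Df(0)\ne\tr L$.
\item By \cite{BL}, $f$ preserves no smooth affine connection and no smooth symplectic form.
\item The value of $d_0$ given by the proof is very large. We make no attempt to optimize it.
\end{enumerate}
\end{remark}

\subsection{Applications to partially hyperbolic Anosov systems}
Xu and Zhang observed that their rigidity theorem fails outside dimension three, using examples with $C^1$ distributions \cite{XZ}. One might hope to restore it by asking for more regularity. In high dimension this is impossible.

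\begin{corollary}\label{cor ph}
For $d\ge d_0$ there is a real analytic, volume preserving, partially hyperbolic Anosov diffeomorphism of $\TT^{d+2}$, with one-dimensional contracting center, whose distributions $E^s$, $E^c$, $E^u$ are all real analytic and which is not $C^1$-rigid.
\end{corollary}

\subsection{Applications to Diophantine translations}
A smooth circle diffeomorphism with Diophantine rotation number is smoothly conjugate to a rotation \cite{Her,Yoc}. The stable flow of our examples shows that this has no analogue in high dimension, even if a topological conjugacy and an invariant volume are given in advance.

\begin{corollary}\label{cor dio}
For $d\ge d_0$, the flow of $X$ preserves an analytic volume and is topologically conjugate to a Diophantine linear flow. It is not $C^1$ conjugate to any linear flow. For almost every $t$, its time-$t$ map is topologically conjugate to a Diophantine translation of $\TT^d$ and is not $C^1$ conjugate to any translation.
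\end{corollary}

\subsection{The mechanism}
Let $L$ be the companion matrix of $x^d-19x+1$. It has one contracting eigenvalue $\lambda\approx1/19$, with eigenvector $\omega$. The angles $\theta_j=\theta_0\circ L^j$ turn with speed $\lambda^j$ under the linear flow $\omega$, and they satisfy
\[
\theta_d=19\,\theta_1-\theta_0 .
\]
Perturb $L$ by a wave of amplitude $\eps$ in the angle $\theta_0$. To first order, the stable direction acquires a wave of amplitude about $\eps\lambda^j$ in each angle $\theta_j$. This is a Weierstrass-type series, and it is the usual reason why $E^s$ is not smooth.

However, one wave in $\theta_0$ and nineteen waves in $\theta_1$ interact nonlinearly to produce a wave in $\theta_d$, of amplitude about $\eps^{20}$. If $\eps^{19}\approx\lambda^d$, this wave can cancel the $d$-th term of the series, and with it the whole tail. The required amplitude $\eps$ is exponentially small in $d$. So for large $d$ the cancellation takes place in a perturbative regime, where all other interactions can be controlled.

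\subsection{More historical remarks and problems}
The equation $f_*X=\lambda X$ says that $X$ is a fixed point of renormalization. The scheme that we use, in which a linear rescaling is followed by the elimination of non-resonant modes, is due to Koch \cite{Ko99}. It was adapted to flows on tori by Lopes Dias \cite{LD}. Non-trivial fixed points govern the breakup of invariant tori. They appear in the two-wave approximation of Escande and Doveil \cite{ED} and in the work of MacKay \cite{Mac}. Koch established such fixed points for Hamiltonians and for skew products by computer-assisted proofs \cite{Ko04,Ko21}, and these results suggested the present approach. For the link between self-renormalizable circle maps and Anosov diffeomorphisms of $\TT^2$, see \cite{PRF}.

What is new here is the use of the dimension to create a small parameter, together with a weight on frequencies that isolates a single resonance. The resulting fixed point is so small that its scaling map is an Anosov diffeomorphism of the whole torus.

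We do not know the least dimension in which Problem \ref{prob} has a negative answer. Our examples also leave open whether a smooth splitting implies $C^0$-rigidity on an arbitrary manifold.

\subsection{Organization of the paper}
Section \ref{sec statement} states the fixed point theorem behind our results. Section \ref{sec prel} contains the arithmetic of frequencies. The renormalization operator is defined in Section \ref{sec ren}, and its fixed point is found in Section \ref{sec fixed}. Section \ref{sec rest} deduces the results of this introduction.

\section{Notation and the statement of the fixed point theorem}\label{sec statement}

Throughout, $a=19$, and all statements are made for $d$ large enough. The letter $C$ denotes positive constants that are \emph{independent of $d$} and may change from line to line. We put
\[
\eps=a^{-d/a},
\]
so that $d^C\eps^{\beta}\to0$ for every $\beta>0$.

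\subsection{The linear model}
Let $\TT^d=\RR^d/2\pi\ZZ^d$, let $\chi(x)=x^d-ax+1$, and let
\[
L(\theta_0,\dots,\theta_{d-1})=(\theta_1,\dots,\theta_{d-1},a\theta_1-\theta_0).
\]
Then $L\in GL_d(\ZZ)$, and each root $z$ of $\chi$ is an eigenvalue with eigenvector $e_z=(1,z,\dots,z^{d-1})$. We identify the lattice of frequencies $\ZZ^d$ with $\ZZ[x]/(\chi)$, using the basis $1,x,\dots,x^{d-1}$. Then
\[
k\cdot L\theta=(xk)\cdot\theta,\qquad k\cdot e_z=k(z),\qquad x^{-1}=a-x^{d-1}.
\]
We write $\theta_j=x^j\cdot\theta$ for all $j\ge0$.

\begin{lemma}\label{lem roots}
The polynomial $\chi$ has exactly one root $\lambda$ in the closed unit disc. It satisfies $1/a<\lambda<2/a$ and $a\lambda=1+\lambda^d$. Every other root $z$ satisfies $|z|^d\ge a-1$ and $|z|^{d-1}\le a+1$. There is a root $\zeta$ with $|\zeta|>1$ and $\im\zeta\le-1/2$.
\end{lemma}
\begin{proof}
On the unit circle $|x^d+1|<|ax|$, so the first claim follows from Rouch\'e's theorem. We have $\chi(1/a)>0>\chi(2/a)$. If $|z|>1$, then $|z|^d=|az-1|$ lies between $a-1$ and $(a+1)|z|$. Finally, the squares of the roots add up to $0$, so some root has $\re z^2<0$. It is not $\lambda$, hence $|\im z|>1/2$.
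\end{proof}

Fix such a $\zeta$ and put
\[
s=-\im\zeta\in[1/2,2],\qquad \omega=e_\lambda,\qquad F=\mathrm{span}_\RR(\re e_\zeta,\im e_\zeta).
\]
We declare the displayed basis of the plane $F$ to be orthonormal. In this basis $L|_F$ is the similarity
\begin{equation}\label{eq LF}
L|_F=\begin{pmatrix}\re\zeta&-s\\ s&\re\zeta\end{pmatrix}
\end{equation}
of ratio $|\zeta|$. For a frequency $k$ define two vectors of $F$ by
\[
k_F=(\re k(\zeta),\im k(\zeta)),\qquad k^\perp=(-\im k(\zeta),\re k(\zeta)).
\]
Then $k\cdot u=\langle k_F,u\rangle$ for $u\in F$. The pairing $k\cdot l^\perp$ is antisymmetric in $(k,l)$, and
\begin{equation}\label{eq perp}
x^0\cdot(x^1)^\perp=s,\qquad Lk_F=|\zeta|^2(x^{-1}k)_F,\qquad Lk^\perp=|\zeta|^2(x^{-1}k)^\perp .
\end{equation}
For an $F$-valued function $U$, we denote by $D_FU$ the $2\times2$ matrix of its derivatives along $F$. Its trace is $\dv U$.

\subsection{The fixed point}
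For a diffeomorphism $\Psi$ and a vector field $B$, put
\[
\Psi^\sharp B=\det D\Psi\cdot(D\Psi)^{-1}(B\circ\Psi).
\]
This is the pull-back of $B$ regarded as a $(d-1)$-form.

\begin{theorem}[Non-trivial fixed point]\label{thm fixed}
There are real analytic functions $r:\TT^d\to\RR$ and $U,\psi:\TT^d\to F$, with $\psi$ odd, such that $B=(1+r)\omega+U$ and $\Psi=\id+\psi$ satisfy
\begin{equation}\label{eq fixed}
\dv B=0,\qquad B=\Psi^\sharp(\lambda^{-1}L_*B).
\end{equation}
Moreover, for some $\alpha\in[C^{-1}\eps,C\eps]$,
\begin{equation}\label{eq leading}
\sup|r|\le d^C\eps^2,\qquad
\sup\left\|D_F\psi-\begin{pmatrix}0&0\\2\alpha\cos\theta_0&0\end{pmatrix}\right\|\le d^C\eps^2 .
\end{equation}
\end{theorem}

The diffeomorphism in Theorem \ref{thm main} will be $f=\Psi^{-1}\circ L$.

\section{Preliminaries}\label{sec prel}

\subsection{Short relations}
For $Q=\sum p_jx^j\in\ZZ[x]$ let $|Q|_1=\sum|p_j|$.

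\begin{lemma}\label{lem short}
If $p_0\neq0$, $|Q|_1\le a+1$ and $Q\ne\pm(1-ax)$, then $|Q(\lambda)|\ge1/(2a)$. Consequently, every non-zero $Q\in\ZZ[x]$ with $Q(\lambda)=0$ has $|Q|_1\ge a+2$.
\end{lemma}
\begin{proof}
We may assume $p_0>0$. If $p_0\ge2$, then $Q(\lambda)\ge2-(a-1)\lambda>1$. If $p_0=1$, then
\[
Q(\lambda)\ge1-(a-1)\lambda-\lambda^2>1/(2a).
\]
For the second claim, divide by a power of $x$ and note that $1-a\lambda\neq0$.
\end{proof}

\subsection{Words and weights}
Put
\[
J=\lceil100\log d\rceil,\quad \bd=d+J,\quad \sigma=a^{-J},\quad \rho=\tfrac34\log(1/\eps),\quad \gamma=\tfrac23\log a .
\]
Note that $\sigma\to0$ and $\sigma^{-1}\le d^C$.

The \emph{letters} are the frequencies $\pm x^j$ with $0\le j\le\bd$. The \emph{cost} of $\pm x^j$ is
\[
\kappa_j=\rho+\gamma j .
\]
Since $\gamma d=\frac89a\rho<16.89\rho$ and $J=o(\rho)$, we have
\begin{equation}\label{eq cost}
\kappa_J\le2\rho,\qquad\kappa_\bd\le(a-1.1)\rho .
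\end{equation}
A \emph{word} is a finite sequence of letters. It represents their sum, and its cost is the sum of their costs.

\begin{definition}
For a frequency $k$, let $|k|$ be the least number of letters in a word representing $k$, with $|0|=0$. For $i=1,2$, let $w_i(k)$ be the least cost of a word with at least $i$ letters that represents $k$.
\end{definition}

Clearly $w_1\le w_2$, $w_2\ge2\rho$ and $w_1(0)=w_2(0)=2\rho$. Concatenation of words gives
\begin{equation}\label{eq subadd}
w_2(k+l)\le w_1(k)+w_1(l).
\end{equation}
We have $w_1(k)=w_2(k)$ unless $k$ is a letter. Each letter has $\ell^1$-norm at most $a+1$ in $\ZZ^d$, and $|\zeta|^{\bd}\le C$. Hence
\begin{equation}\label{eq compare}
w_1(k)\ge\rho|k|\ge C^{-1}\|k\|_{\ell^1},\qquad\|k_F\|\le C|k| .
\end{equation}

\begin{lemma}\label{lem letters}
For $0\le j\le\bd$ we have $w_1(x^j)=\kappa_j$ and $w_2(x^j)=\kappa_j+2\rho$.
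\end{lemma}
\begin{proof}
The words $(x^j)$ and $(x^j,1,-1)$ give the upper bounds. Consider a word with at least two letters that represents $x^j$. If its sum in $\ZZ[x]$ is $x^j$, then it contains $x^j$ and a cancelling pair. Otherwise it has at least $a+1$ letters by Lemma \ref{lem short}. In both cases its cost is at least $\kappa_j+2\rho$, by \eqref{eq cost}.
\end{proof}

\subsection{Resonant frequencies}

\begin{definition}
A frequency $k$ is \emph{resonant} if $|k(\lambda)|\le\sigma|k|$, or if $k=\pm x^j$ with $1\le j\le\bd$.
\end{definition}

Thus $0$ is resonant, and $\pm x^0$ are the only non-resonant letters. Lemma \ref{lem short} also gives:
\begin{equation}\label{eq nonres}
\text{if } \deg Q\le\bd,\ |Q|_1\le a\text{ and }p_0\ne0,\text{ then $Q$ represents a non-resonant frequency.}
\end{equation}

Renormalization replaces a frequency $k$ by $x^{-1}k$ and multiplies its amplitude by about $a$. The next lemma says that the weight more than compensates for this, except on letters.

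\begin{lemma}\label{lem drop}
If $k$ is resonant and is neither $0$ nor a letter, then
\[
w_2(x^{-1}k)+\tfrac1{100}|x^{-1}k|\le w_2(k)-3.8 .
\]
\end{lemma}
\begin{proof}
Every word representing $k$ has at least two letters. Take one of least cost. It has no cancelling pair, so it is described by a polynomial $Q=\sum_{j\le\bd}p_jx^j$. Put $n=|Q|_1\ge2$. We have $|Q(\lambda)|\le\sigma n$.

We first show that
\begin{equation}\label{eq p0}
|p_0|\le3n/d^3 .
\end{equation}
Define $q_0=p_0$ and $q_j=p_j+aq_{j-1}$. The relation $x^j=ax^{j+1}-x^{j+d}$ shows that, for $1\le m\le J$,
\[
\sum_{j\le m}p_jx^j=q_mx^m-\sum_{j<m}q_jx^{j+d}\quad\text{in }\ZZ[x]/(\chi).
\]
This substitution cannot lower the cost. By \eqref{eq cost} and $|p_j|\ge a|q_{j-1}|-|q_j|$, we get
\[
2|q_m|+(a-1.1)\sum_{j<m}|q_j|\ \ge\ \sum_{j\le m}|p_j|\ \ge\ (a-1)\sum_{j<m}|q_j|-|q_m| .
\]
So $|q_m|\ge\frac1{30}\sum_{j<m}|q_j|$ for $1\le m\le J$. Since $100\log(31/30)>3$, it follows that
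\[
|q_J|\ge\tfrac1{30}\left(\tfrac{31}{30}\right)^{J-1}|p_0|\ge d^3|p_0| .
\]
On the other hand $q_J=a^J\sum_{j\le J}p_ja^{-j}$ and $|\lambda-1/a|\le\lambda^d$. Therefore
\[
|q_J|\le a^J|Q(\lambda)|+a^J\lambda^{J+1}n+a^JJ\lambda^dn\le3n .
\]
This proves \eqref{eq p0}.

Now build a word for $x^{-1}k$. Replace each letter $\pm x^j$ with $j\ge1$ by $\pm x^{j-1}$. Replace each letter $\pm x^0$ by the $a+1$ letters of $\pm(a-x^{d-1})$. The new word has between $2$ and $n+a|p_0|$ letters. Its cost is at most
\[
w_2(k)-\gamma(n-|p_0|)+2a\rho|p_0| .
\]
Since $\rho\le Cd$, \eqref{eq p0} shows that the left side of the asserted inequality is at most $w_2(k)-(\gamma-\frac1{100}-o(1))n$. As $\gamma>1.96$ and $n\ge2$, the lemma follows.
\end{proof}

\section{The renormalization operator}\label{sec ren}

\subsection{Function spaces}
For a scalar, vector or matrix valued function $\phi=\sum\phi_ke^{ik\cdot\theta}$, put
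\[
\|\phi\|_i=\sum_k|\phi_k|e^{w_i(k)}\quad(i=1,2),\qquad\|\phi\|_*=\sum_k|\phi_k|e^{w_1(k)+|k|/100}.
\]
We allow complex values, in order to use Cauchy estimates. All our constructions send real data to real data. By \eqref{eq compare}, functions with $\|\phi\|_1<\infty$ are analytic.

Let $P$ be the projection onto the resonant Fourier modes. We call $\phi$ \emph{resonant} if $P\phi=\phi$ and \emph{non-resonant} if $P\phi=0$. We use three estimates. First, by \eqref{eq subadd}, scalar functions satisfy
\begin{equation}\label{eq prod}
\|\phi\phi'\|_2\le\|\phi\|_1\|\phi'\|_1 .
\end{equation}
Second, let $\eta$ be non-resonant and $F$-valued, and let $\psi=\partial_\omega^{-1}\eta$, so that $\psi_k=\eta_k/(ik(\lambda))$. Then \eqref{eq compare} gives
\begin{equation}\label{eq div}
\|\psi\|_i+\|D_F\psi\|_i\le C\sigma^{-1}\|\eta\|_i\qquad(i=1,2).
\end{equation}
Third, if $\psi$ is $F$-valued and $\|\psi\|_1$ is less than a small constant, then
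\begin{equation}\label{eq comp}
\|\phi\circ(\id+\psi)-\phi\|_2\le\sum_k|\phi_k|e^{w_1(k)}\left(e^{C|k|\|\psi\|_1}-1\right)\le C\|\phi\|_*\|\psi\|_1 .
\end{equation}

A \emph{field} is a pair $b=(r,U)$ with values in $\RR\oplus F$ or its complexification, endowed with the Euclidean norm. It stands for the vector field $B=(1+r)\omega+U$. We call $b$ \emph{admissible} if
\[
b(-\theta)=b(\theta),\qquad \dv B=\partial_\omega r+\dv U=0,\qquad\int r=0 .
\]
Let $\cB$ be the Banach space of resonant admissible fields, with the norm $\|\cdot\|_2$.

\subsection{Rescaling}
The map $B\mapsto\lambda^{-1}L_*B$ acts on fields by
\[
\cL(r,U)=(r\circ L^{-1},\ \lambda^{-1}LU\circ L^{-1}).
\]
It preserves admissibility. It moves the coefficient at $k$ to the frequency $x^{-1}k$, and multiplies its norm by at most $|\zeta|/\lambda<a|\zeta|$.

The admissible fields with frequencies $\pm x^j$ form a plane, with orthogonal basis
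\[
h_j=2\cos\theta_j\,\big(0,(x^j)^\perp\big),\qquad g_j=2\cos\theta_j\,\big(1,-\lambda^j|\zeta|^{-2j}(x^j)_F\big).
\]
By \eqref{eq perp},
\begin{equation}\label{eq hg}
\cL h_j=\tau h_{j-1},\qquad\cL g_j=g_{j-1},\qquad\text{where }\tau=|\zeta|^2/\lambda .
\end{equation}
Note that $C^{-1}a^j\le\tau^j\le Ca^j$ for $0\le j\le\bd$.

For $v\in\CC^\bd$ put $h(v)=\sum_{j=1}^\bd v_jh_j$. Let $\cZ\subset\cB$ consist of the fields whose component at $\pm x^j$ is a multiple of $g_j$ for each $1\le j\le\bd$. Every $b\in\cB$ is uniquely of the form $h(v)+Z$ with $Z\in\cZ$. The projection $\Pi b=Z$ has norm one.

\begin{lemma}\label{lem linear}
For $b\in\cB$ we have $\|\cL b\|_*\le C\|b\|_1$ and $\|\cL b\|_2\le C\|b\|_2$. The operator $I-\Pi P\cL$ is invertible on $\cZ$, and its inverse has norm at most $2$.
\end{lemma}
\begin{proof}
The first two bounds follow mode by mode from Lemmas \ref{lem letters} and \ref{lem drop}.

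If $Z\in\cZ$ has zero mean, then $\|\cL Z\|_2\le\frac12\|Z\|_2$. Indeed, on frequencies which are not letters, Lemma \ref{lem drop} gives the factor $a|\zeta|e^{-3.8}<\frac12$. On $g_j$, Lemma \ref{lem letters} and \eqref{eq hg} give the factor $\sqrt2e^{-\gamma}<\frac12$.

The constant admissible fields are the $(0,U_0)$. On them $\cL=\lambda^{-1}L|_F$, so $I-\cL$ has an inverse of norm less than $1$.
\end{proof}

\subsection{Elimination of the non-resonant modes}
Let $\psi$ be odd and $F$-valued. Put $\Psi=\id+\psi$, $A=I+D_F\psi$ and $\eta=\partial_\omega\psi$. Then $\det D\Psi=\det A$, and $D\Psi(\omega)=\omega+\eta$. Hence $\Psi^\sharp$ sends the field $b=(r,U)$ to the field $(\tilde r,\tilde U)$ given by
\begin{equation}\label{eq pull}
1+\tilde r=\det A\,(1+r\circ\Psi),\qquad\tilde U=\adj A\,\big(U\circ\Psi-(1+r\circ\Psi)\eta\big).
\end{equation}
This operation preserves admissibility. For real data this follows from the identity $\dv\Psi^\sharp B=\det D\Psi\cdot(\dv B)\circ\Psi$ and the change of variables formula. For complex data it follows by analytic continuation.

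Write
\begin{equation}\label{eq N}
\Psi^\sharp b=b+(\dv\psi,-\eta)+N(b,\psi),\qquad N=(N_r,N_U).
\end{equation}
Each term in the Taylor series of $N$ is a product of at least two factors, all of them derivatives of $b$ or of $\psi$ (possibly of order zero). At most one factor comes from $b$, so at least one comes from $\psi$. Since $\adj(I+M)=I+(\tr M)I-M$ for $2\times2$ matrices, the part of $N$ that is bilinear in $(U,\psi)$ is
\begin{equation}\label{eq bil}
\big(0,\ (D_FU)\psi+(\dv\psi)U-(D_F\psi)U\big).
\end{equation}

\begin{lemma}\label{lem elim}
Let $b'=(r',U')$ be admissible, with $\|b'\|_*<\sigma^3$. There is an even, non-resonant, $F$-valued function $\eta$, depending holomorphically on $b'$, such that with $\psi=\partial_\omega^{-1}\eta$,
\begin{equation}\label{eq eta}
\eta=(I-P)\big(U'+N_U(b',\psi)\big).
\end{equation}
It satisfies $\|\eta\|_1\le2\|b'\|_*$ and $\|N(b',\psi)\|_2\le C\sigma^{-2}\|b'\|_*^2$. The field $\cN(b')=PN(b',\psi)$ belongs to $\cB$, and
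\begin{equation}\label{eq elim}
\Psi^\sharp b'=Pb'+\cN(b').
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq prod}--\eqref{eq comp} and \eqref{eq pull}, the map $(b',\eta)\mapsto N(b',\partial_\omega^{-1}\eta)$ is holomorphic for $\|b'\|_*+\|\eta\|_1<\sigma^2$. There it satisfies
\[
\|N\|_2\le C\sigma^{-2}(\|b'\|_*+\|\eta\|_1)^2 .
\]
By the Cauchy estimates, the right side of \eqref{eq eta} is a contraction of the ball $\|\eta\|_1\le2\sigma^3$, with Lipschitz constant $C\sigma$. This gives $\eta$ and the two bounds.

Equation \eqref{eq eta} says that the component $\tilde U$ of $\Psi^\sharp b'$ is resonant. Since $\partial_\omega\tilde r=-\dv\tilde U$, the component $\tilde r$ is resonant too. Applying $P$ to \eqref{eq N} gives \eqref{eq elim}, which shows that $\cN(b')$ is admissible.
\end{proof}

By \eqref{eq elim}, any small real solution $b\in\cB$ of
\begin{equation}\label{eq ren}
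b=P\cL b+\cN(\cL b)
\end{equation}
gives a solution of \eqref{eq fixed}. The right side of \eqref{eq ren} is the renormalization operator.

\section{Construction of the fixed point}\label{sec fixed}
In this section we prove Theorem \ref{thm fixed}.

\subsection{Reduction to finitely many equations}
Write $b=h(v)+Z$. By \eqref{eq hg} we have $\Pi P\cL h(v)=0$. So the $\cZ$-component of \eqref{eq ren} reads
\begin{equation}\label{eq Z}
Z=(I-\Pi P\cL)^{-1}\Pi\,\cN\big(\cL(h(v)+Z)\big).
\end{equation}
Suppose that $\|h(v)\|_1<\sigma^4$. By Lemmas \ref{lem linear} and \ref{lem elim} and the Cauchy estimates, the right side is a contraction of the ball $\|Z\|_2\le\sigma^4$. Its fixed point $Z(v)$ is holomorphic in $v$.

From now on
\[
b=h(v)+Z(v),\qquad b'=\cL b,
\]
and $\eta$, $\psi$, $N=N(b',\psi)$ are given by Lemma \ref{lem elim}. All of them are functions of $v$. Put $\Phi=P\cL Z+PN$. Then
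\begin{equation}\label{eq quad}
\|Z\|_2+\|N\|_2+\|\Phi\|_2\le C\sigma^{-2}\|h(v)\|_1^2 .
\end{equation}
Let $\Phi_j(v)$ be the $h_j$-coordinate of $\Phi$. What remains of \eqref{eq ren} is the system
\begin{equation}\label{eq red}
v_j=\tau v_{j+1}+\Phi_j(v),\qquad1\le j\le\bd,\qquad v_{\bd+1}:=0 .
\end{equation}

We study it for real $v$ such that
\begin{equation}\label{eq range}
|v_j|\le C_1\eps a^{-j}\qquad(1\le j\le\bd),
\end{equation}
where $C_1$ is any fixed constant. By Lemma \ref{lem letters}, such $v$ satisfy
\begin{equation}\label{eq hv}
\|h(v)\|_1\le C\eps^{1/4}.
\end{equation}

\begin{proposition}\label{prop reduced}
Put $K=s^a\prod_{m=0}^{a-1}(1-m\lambda)^{-1}\in[C^{-1},C]$. For $v$ as in \eqref{eq range},
\begin{align*}
|\Phi_j(v)|&\le d^C\eps^{7/6}a^{-j}\qquad(j\ne d),\\
|\Phi_d(v)-K(\tau v_1)(\tau v_2)^a|&\le d^C\eps^{7/6}a^{-d}.
\end{align*}
\end{proposition}

The proof occupies the next three subsections. A superscript $(n)$ denotes the homogeneous part of degree $n$ in $v$. Thus $b^{(1)}=h(v)$ and $\Phi^{(1)}=0$.

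\subsection{Terms of high order}
The map $\Phi$ is holomorphic and bounded by $1$ on the ball $\|h(v)\|_1<\sigma^4$. By \eqref{eq hv}, it follows that $\|\Phi^{(n)}\|_2\le(d^C\eps^{1/4})^n$. Lemma \ref{lem letters} gives $e^{-w_2(x^j)}=\eps^{9/4}a^{-2j/3}$. Moreover $a^{j/3}\le d^C\eps^{-a/3}$ for $j\le\bd$. Therefore
\begin{equation}\label{eq tail}
\sum_{n\ge a+2}|\Phi^{(n)}_j|\le d^C\eps^{(a+2)/4+9/4-a/3}a^{-j}=d^C\eps^{7/6}a^{-j}.
\end{equation}

\subsection{Terms of low order}
For $Q=\sum p_jx^j\in\ZZ[x]$ put $\langle Q\rangle=\sum j|p_j|$. An \emph{expansion of order $n$} of a function $\phi$ is a finite sum
\[
\phi=\sum_Q\phi_Qe^{iQ\cdot\theta},\qquad\text{with}\qquad\sum_Q|\phi_Q|a^{\langle Q\rangle}\le d^C\eps^n,
\]
taken over polynomials $Q\in\ZZ[x]$ with $\deg Q\le\bd$ and $|Q|_1\le n$. Different polynomials may represent the same frequency. A term is \emph{full} if $|Q|_1=n$.

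We multiply expansions by adding the polynomials in $\ZZ[x]$. Since $\langle Q+Q'\rangle\le\langle Q\rangle+\langle Q'\rangle$, orders add under multiplication. A full term of a product comes only from full terms of the factors, with no cancellation between their polynomials. The operators $P$, $\partial_\omega$ and $D_F$ act term by term. So does $\partial_\omega^{-1}$ on non-resonant terms. For $n\le a+1$ they all preserve the order, because $\sigma^{-1}\le d^C$.

\begin{lemma}\label{lem low}
For $1\le n\le a$, the functions $b^{(n)}$, $b'^{(n)}$, $\eta^{(n)}$, $\psi^{(n)}$ have expansions of order $n$. For $2\le n\le a+1$, so does $N^{(n)}$. Moreover:
\begin{enumerate}
\item $b^{(n)}$ and $b'^{(n)}$ have no full terms if $n\ge2$;
\item every full term of $\eta^{(n)}$, $\psi^{(n)}$ or $N^{(n)}$ has $p_0\neq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $n=1$ we have $b'^{(1)}=\sum_j\tau v_jh_{j-1}$. By \eqref{eq eta},
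\begin{equation}\label{eq eta1}
\eta^{(1)}=2\tau v_1\cos\theta_0\,(x^0)^\perp .
\end{equation}
So the claims follow from \eqref{eq range}.

Let $2\le n\le a+1$, and suppose the lemma holds for smaller orders. The function $N^{(n)}$ is a sum of a bounded number of products of derivatives of $b'^{(m)}$ and $\psi^{(m)}$ with $m<n$. This gives its expansion. Each product has a factor coming from $\psi$, which proves (2) for $N^{(n)}$.

Now let $n\le a$. By \eqref{eq Z},
\[
b^{(n)}=Z^{(n)}=(I-\Pi P\cL)^{-1}\Pi PN^{(n)} .
\]
By \eqref{eq nonres}, all terms of $PN^{(n)}$ have $p_0=0$. In particular none of them is full. By Lemma \ref{lem short}, a polynomial with $|Q|_1\le a$ represents $0$ or a letter only if it is itself $0$ or that letter. So the terms with $|Q|_1\le1$ are the actual Fourier components of the admissible field $PN^{(n)}$. The projection $\Pi$ turns those with $|Q|_1=1$ into multiples of the $g_j$, and leaves all other terms unchanged.

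On a term with $p_0=0$, the operator $\cL$ replaces $Q$ by $Q/x$. This keeps $|Q|_1$ and lowers $\langle Q\rangle$ by $|Q|_1$. The norm of the coefficient is multiplied by at most $a|\zeta|$, and by at most $\sqrt2$ in the case of $g_j$. If $Q/x$ has a non-zero constant term, then $P$ removes the term, by \eqref{eq nonres}. Hence $\Pi P\cL$ contracts $\sum_{Q\ne0}|\phi_Q|a^{\langle Q\rangle}$ by a factor less than $\frac12$. On the constant term we invert as in Lemma \ref{lem linear}.

This gives expansions of $b^{(n)}$ and of $b'^{(n)}=\cL b^{(n)}$ without full terms. Finally, $\eta^{(n)}=(I-P)(U'^{(n)}+N_U^{(n)})$ and $\psi^{(n)}=\partial_\omega^{-1}\eta^{(n)}$. So they have expansions of order $n$, whose full terms come from $N^{(n)}$.
\end{proof}

\begin{lemma}\label{lem which}
Let $2\le n\le a+1$. Suppose that a term of $N^{(n)}$ with polynomial $Q$ represents the frequency $x^j$, where $j\ge0$ is arbitrary. Then one of the following holds:
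\begin{enumerate}[(i)]
\item $Q=x^j$ and $j\le\bd$;
\item $n=a+1$ and $j\le1$;
\item $n=a+1$, $j=d$ and $Q=ax-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Q\ne x^j$, Lemma \ref{lem short} applied to $Q-x^j$ gives $|Q|_1\ge a+1$. So $n=a+1$ and the term is full. Hence $p_0\ne0$. By Lemma \ref{lem short} again, either $\lambda^j=Q(\lambda)\ge1/(2a)$, which gives (ii), or $Q=\pm(1-ax)$, which gives (iii).
\end{proof}

\subsection{The resonant term}

\begin{lemma}\label{lem coeff}
The term of $N^{(a+1)}$ with polynomial $1-ax$ has coefficient
\[
K(\tau v_1)(\tau v_2)^a\,\big(0,(x^d)^\perp\big).
\]
\end{lemma}
\begin{proof}
Put $Q_m=1-mx$. We show by induction on $0\le m\le a-1$ that the coefficient of $Q_m$ in $\eta^{(m+1)}$ is $y_mQ_m^\perp$, and that the coefficient of $Q_{m+1}$ in $N^{(m+2)}$ is $(0,y_{m+1}Q_{m+1}^\perp)$. Here
\begin{equation}\label{eq rec}
y_0=\tau v_1,\qquad y_{m+1}=-\frac{s\,\tau v_2}{1-m\lambda}\,y_m .
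\end{equation}

For $m=0$ the claim on $\eta$ is \eqref{eq eta1}. For $m\ge1$ it follows from the previous step and \eqref{eq eta}, because $Q_m$ is non-resonant and $b'^{(m+1)}$ has no full terms.

The term $Q_{m+1}$ of $N^{(m+2)}$ is full, and its constant coefficient is $1$. By Lemma \ref{lem low}(2), a product contributing to it has exactly one factor coming from $\psi$. It therefore has exactly one factor coming from $b'$. By Lemma \ref{lem low}(1), that factor comes from $b'^{(1)}$, whose $r$-component vanishes. So the only contribution is the bilinear expression \eqref{eq bil}, evaluated on
\[
\psi=\frac{y_m}{i(1-m\lambda)}\,Q_m^\perp e^{iQ_m\cdot\theta},\qquad U=\tau v_2\,(x^1)^\perp e^{-i\theta_1}.
\]
Here $\dv\psi=0$. By \eqref{eq perp}, $Q_m\cdot(x^1)^\perp=s$ and $x^1\cdot Q_m^\perp=-s$. Hence
\[
(D_FU)\psi-(D_F\psi)U=\frac{s\,\tau v_2\,y_m}{1-m\lambda}\big((x^1)^\perp-Q_m^\perp\big)e^{iQ_{m+1}\cdot\theta}=y_{m+1}Q_{m+1}^\perp e^{iQ_{m+1}\cdot\theta}.
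\]
This completes the induction.

Finally $Q_a^\perp=-(x^d)^\perp$. Since $a$ is odd, \eqref{eq rec} gives $-y_a=K(\tau v_1)(\tau v_2)^a$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop reduced}]
By \eqref{eq tail}, it suffices to consider $\Phi^{(n)}_j$ for $2\le n\le a+1$.

We first check that $P\cL Z^{(n)}$ has no $h_j$-component. For $j<\bd$ this follows from $\cL g_{j+1}=g_j$. For $j=\bd$ we need $Z^{(n)}$ to vanish at the frequency $x^{\bd+1}$. By the Neumann series for \eqref{eq Z}, this coefficient depends only on the coefficients of $N^{(n)}$ at the frequencies $x^i$ with $i>\bd$. These vanish by Lemma \ref{lem which}.

So $\Phi_j^{(n)}$ is the $h_j$-coordinate of $PN^{(n)}$. By Lemma \ref{lem low}, the terms of types (i) and (ii) in Lemma \ref{lem which} contribute at most $d^C\eps^2a^{-j}$. This proves the claim for $j\neq d$.

For $j=d$, use evenness to read off the $h_d$-coordinate at the frequency $-x^d$. The proof of Lemma \ref{lem which} applies equally to $-x^d$. It shows that the only polynomials involved are $-x^d$, which contributes at most $d^C\eps^2a^{-d}$, and $1-ax$. Lemma \ref{lem coeff} concludes the proof.
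\end{proof}

\subsection{Proof of Theorem \ref{thm fixed}}
We use the Poincar\'e--Miranda theorem \cite{Ku}: a continuous map from a box in $\RR^n$ to $\RR^n$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two faces normal to the $j$-th axis.

Introduce the variables $u_j=\tau^j(v_j-\tau v_{j+1})$, so that
\[
\tau^jv_j=\sum_{i\ge j}u_i .
\]
The system \eqref{eq red} becomes $u_j-\tau^j\Phi_j=0$. Put $\alpha_0=(K\tau^{d-a})^{-1/a}$. Since $\eps^a=a^{-d}$, we have $\alpha_0\in[C^{-1}\eps,C\eps]$. Consider the box
\[
|u_j|\le\eps^{9/8}\quad(j\ne d),\qquad\tfrac12\alpha_0\le u_d\le2\alpha_0 .
\]
On this box \eqref{eq range} holds, and both $\tau v_1$ and $\tau^2v_2$ equal $u_d+O(d\eps^{9/8})$. Proposition \ref{prop reduced} gives
\begin{align*}
u_j-\tau^j\Phi_j&=u_j+O(d^C\eps^{7/6})\qquad(j\ne d),\\
u_d-\tau^d\Phi_d&=u_d\big(1-(u_d/\alpha_0)^a\big)+O(d^C\eps^{9/8}).
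\end{align*}
Since $7/6>9/8>1$, the sign conditions hold. So the system has a real solution in the box. The corresponding real analytic $b=(r,U)$ and $\psi$ satisfy \eqref{eq ren}, and hence \eqref{eq fixed}.

It remains to check \eqref{eq leading}, with $\alpha=\tau v_1\in[C^{-1}\eps,C\eps]$. Since $w_2\ge2\rho$, every function satisfies $\sup|\phi|\le\eps^{3/2}\|\phi\|_2$. By \eqref{eq quad} and \eqref{eq hv},
\[
\|Z\|_2+\|N\|_2\le d^C\eps^{1/2}.
\]
The function $r$ is the first component of $Z$, so $\sup|r|\le d^C\eps^2$.

By \eqref{eq eta}, $\eta-\eta^{(1)}$ is the non-resonant part of the second component of $\cL Z+N$. So Lemma \ref{lem linear} and \eqref{eq div} give
\[
\sup\|D_F\psi-D_F\psi^{(1)}\|\le d^C\eps^2 .
\]
By \eqref{eq eta1}, $\psi^{(1)}=2\alpha\sin\theta_0\,(x^0)^\perp$. Since $(x^0)_F=(1,0)$ and $(x^0)^\perp=(0,1)$, this is \eqref{eq leading}. \qed

\section{Proofs of the main theorem and its corollaries}\label{sec rest}

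\subsection{Proof of Theorem \ref{thm main}}
Take $r,U,\psi$ from Theorem \ref{thm fixed}. By \eqref{eq leading}, $\det D\Psi=\det(I+D_F\psi)>0$. As $\Psi$ is homotopic to the identity, it is an analytic diffeomorphism. Define
\[
f=\Psi^{-1}\circ L,\qquad\mu=(1+r)\,d\theta,\qquad X=\frac{B}{1+r}=\omega+\frac U{1+r}.
\]

\emph{The invariant volume.} By \eqref{eq pull}, the $\omega$-component of \eqref{eq fixed} reads
\[
1+r=\det D\Psi\cdot(1+r\circ L^{-1})\circ\Psi .
\]
This means $\Psi_*\mu=L_*\mu$ as measures. So $f$ preserves $\mu$.

\emph{The splitting.} Dividing \eqref{eq fixed} by the last identity gives $\Psi_*X=\lambda^{-1}L_*X$, that is,
\[
f_*X=\lambda X .
\]
Let $E^u$ be the unstable hyperplane of $L$. It contains $F$, so $X$ is transverse to it. Since $\psi$ takes values in $F$, the constant distributions $F$ and $E^u$ are $Df$-invariant, and $Df$ acts as $L$ on $\RR^d/F$. On $F$ we have
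\[
Df|_F=(I+D_F\psi\circ f)^{-1}L|_F .
\]
Here $L|_F$ is a similarity of ratio $|\zeta|\ge(a-1)^{1/d}$, and $\|D_F\psi\|\le C\eps$. So $Df$ uniformly expands both $F$ and $E^u/F$, and therefore it uniformly expands $E^u$. Thus $f$ is Anosov, with the analytic splitting $\RR X\oplus E^u$.

\emph{Non-rigidity.} Since $\psi$ is odd, $f(0)=0$. By \eqref{eq LF} and \eqref{eq leading},
\[
\tr Df(0)-\tr L=-\tr\big(D_F\psi(0)\,L|_F\big)+O(\eps^2)=2\alpha s+O(d^C\eps^2)\ne0 .
\]
Suppose that $f$ is $C^1$ conjugate to an automorphism of an infra-nilmanifold. That manifold has fundamental group $\ZZ^d$, so it is a torus. The linear part of the automorphism is conjugate to the action of $f$ on $H_1(\TT^d,\RR)$, which is $L$. It is also conjugate to $Df(0)$. This contradicts the inequality of traces. \qed

\subsection{Proof of Corollary \ref{cor ph}}
Let $A\in SL_2(\ZZ)$ have an eigenvalue larger than $a$, so that its other eigenvalue is smaller than $\lambda$. The product $f\times A$ is volume preserving, Anosov and partially hyperbolic, with the analytic distributions
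\[
E^s=E^s_A,\qquad E^c=\RR X,\qquad E^u=E^u_f\oplus E^u_A .
\]
The trace of its derivative at $0$ differs from $\tr(L\times A)$. So it is not $C^1$-rigid. \qed

\subsection{Proof of Corollary \ref{cor dio}}
The flow $\varphi_t$ of $X$ preserves $\mu$, because $\dv B=0$.

Every monic integer factor of $\chi$ of positive degree has constant term $\pm1$, so it has a root in the closed unit disc. By Lemma \ref{lem roots}, $\chi$ is therefore irreducible. For $k\neq0$, the product of the numbers $k(z)$ over all roots $z$ is then a non-zero integer. It follows that
\[
|k\cdot\omega|\ge c_d\|k\|^{1-d}
\]
for some $c_d>0$. So $\omega$ is Diophantine. By the Borel--Cantelli lemma, the translation by $t\omega$ is Diophantine for almost every $t$.

On the universal cover write $f=L+\phi$, where $\phi$ is periodic and $F$-valued. The map
\[
H=\id+\sum_{n\ge0}L^{-n-1}\phi\circ f^n
\]
satisfies $H\circ f=L\circ H$. It is the unique such map at bounded distance from the identity, so it is a homeomorphism by \cite{Fr,Man}.

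Since $f^n\circ\varphi_t=\varphi_{\lambda^nt}\circ f^n$, the vector $H(\varphi_t\theta)-H(\theta)$ tends to $0$ under forward iteration of $L$. So it lies in $\RR\omega$. Modulo $F$ it equals $t\omega$. Hence
\[
H\circ\varphi_t=H+t\omega .
\]

Finally, a homeomorphism of $\TT^d$ that conjugates a minimal translation to a translation is affine, and the same holds for linear flows. So if the flow, or one of its minimal time-$t$ maps, had a $C^1$ linearization, then $H$ would be a $C^1$ diffeomorphism. This is excluded by Theorem \ref{thm main}(3). \qed

\begin{thebibliography}{99}

\bibitem{Ano} D.~V. Anosov, Geodesic flows on closed Riemannian manifolds of negative curvature, \emph{Trudy Mat. Inst. Steklov.} 90 (1967).

\bibitem{Av} A.~Avez, Anosov diffeomorphisms, in \emph{Topological Dynamics}, Benjamin, New York, 1968, 17--51.

\bibitem{BFL} Y.~Benoist, P.~Foulon and F.~Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, \emph{J. Amer. Math. Soc.} 5 (1992), 33--74.

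\bibitem{BL} Y.~Benoist and F.~Labourie, Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables, \emph{Invent. Math.} 111 (1993), 285--308.

\bibitem{dlL} R.~de~la Llave, Smooth conjugacy and S-R-B measures for uniformly and non-uniformly hyperbolic systems, \emph{Comm. Math. Phys.} 150 (1992), 289--320.

\bibitem{ED} D.~F. Escande and F.~Doveil, Renormalization method for computing the threshold of the large-scale stochastic instability in two degrees of freedom Hamiltonian systems, \emph{J. Stat. Phys.} 26 (1981), 257--284.

\bibitem{FK} L.~Flaminio and A.~Katok, Rigidity of symplectic Anosov diffeomorphisms on low-dimensional tori, \emph{Ergodic Theory Dynam. Systems} 11 (1991), 427--441.

\bibitem{Fr} J.~Franks, Anosov diffeomorphisms on tori, \emph{Trans. Amer. Math. Soc.} 145 (1969), 117--124.

\bibitem{Gh} \'E.~Ghys, Rigidit\'e diff\'erentiable des groupes fuchsiens, \emph{Publ. Math. IH\'ES} 78 (1993), 163--185.

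\bibitem{Has} B.~Hasselblatt, Bootstrapping regularity of the Anosov splitting, \emph{Proc. Amer. Math. Soc.} 115 (1992), 817--819.

\bibitem{Her} M.~Herman, Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations, \emph{Publ. Math. IH\'ES} 49 (1979), 5--233.

\bibitem{HK} S.~Hurder and A.~Katok, Differentiability, rigidity and Godbillon--Vey classes for Anosov flows, \emph{Publ. Math. IH\'ES} 72 (1990), 5--61.

\bibitem{Ko99} H.~Koch, A renormalization group for Hamiltonians, with applications to KAM tori, \emph{Ergodic Theory Dynam. Systems} 19 (1999), 475--521.

\bibitem{Ko04} H.~Koch, A renormalization group fixed point associated with the breakup of golden invariant tori, \emph{Discrete Contin. Dyn. Syst.} 11 (2004), 881--909.

\bibitem{Ko21} H.~Koch, Golden mean renormalization for the almost Mathieu operator and related skew products, \emph{J. Math. Phys.} 62 (2021).

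\bibitem{Ku} W.~Kulpa, The Poincar\'e--Miranda theorem, \emph{Amer. Math. Monthly} 104 (1997), 545--550.

\bibitem{LD} J.~Lopes Dias, Renormalization of flows on the multidimensional torus close to a KT frequency vector, \emph{Nonlinearity} 15 (2002), 647--664.

\bibitem{Mac} R.~S. MacKay, A renormalisation approach to invariant circles in area-preserving maps, \emph{Physica D} 7 (1983), 283--300.

\bibitem{Man} A.~Manning, There are no new Anosov diffeomorphisms on tori, \emph{Amer. J. Math.} 96 (1974), 422--429.

\bibitem{PRF} A.~A. Pinto, D.~A. Rand and F.~Ferreira, \emph{Fine Structures of Hyperbolic Diffeomorphisms}, Springer, Berlin, 2009.

\bibitem{XZ} D.~Xu and J.~Zhang, Invariant distributions of partially hyperbolic systems: fractal graphs, excessive regularity, and rigidity, arXiv:2411.19665.

\bibitem{Yoc} J.-C. Yoccoz, Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne, \emph{Ann. Sci. \'Ecole Norm. Sup.} 17 (1984), 333--359.

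\end{thebibliography}
\end{document}
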